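\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\parmu}{\mathrm{par}\mu}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\NA}{\mathrm{NA}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\title{Parabolic stability and CSCK metrics in a given K\"ahler class}
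\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach explicit parabolic weights to each K\"ahler class on an iterated blowup of a ruled surface. We show that the existence of a constant scalar curvature K\"ahler metric in the class, K-stability, and parabolic stability for these weights are equivalent. Over a curve of positive genus, this holds for all classes of nonnegative total scalar curvature, and for a range of negative ones in genus at least two. Over the projective line, it holds for classes of large volume that satisfy a Troyanov inequality. A conjecture of LeBrun and Singer on scalar-flat K\"ahler metrics follows, for blowups at points of distinct fibers.
\end{abstract}
\maketitle

\section{Introduction}

Yau, Tian and Donaldson predicted that algebro-geometric stability decides whether a K\"ahler class contains a metric of constant scalar curvature (a \emph{CSCK} metric). Uniform versions of this prediction are now theorems \cite{CC,Li,BJ3,DZ,Tru1,Tru2}, while a counterexample to the original version has been announced \cite{Liu}. The uniform conditions involve all degenerations of the manifold, and they do not tell us which classes on a given manifold carry a metric.

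For geometrically ruled surfaces the answer is given by the stability of a vector bundle \cite{AT}; see \cite{JY} for higher rank. For their blowups, the existence results we know of rely on a circle symmetry and its small deformations \cite{LS}, or require small exceptional curves \cite{AP,RS1,RS2,RS3,Tip,BJT}. Rollin \cite{Rol} compared CSCK metrics, K-stability and parabolic stability on iterated blowups, near a boundary ray of the K\"ahler cone. Our main result decides the question one class at a time, and the exceptional curves may have any size. Its terms are defined in the next two subsections.

\begin{theointro}\label{theo:A}
Let $X$ be an iterated blowup, at $m\ge1$ marked points, of a geometrically ruled surface $\cX\to\Sigma$ of genus $g$. Let $\Omega$ be a K\"ahler class on $X$ for which the fiber $F$ has area $1$. Assume one of the following:
\begin{itemize}
\item[(a)] $g\ge1$ and $c_1(X)\cdot\Omega\ge 1-g$;
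\item[(b)] $g=0$, $\chi(\Omega)\le 2\min_j\gamma_j(\Omega)-\epsilon$ with $\epsilon\in(0,1)$, and $\Omega^2\ge V_0$, where $V_0$ is a constant depending only on $X$ and $\epsilon$.
\end{itemize}
If $X$ has no nontrivial holomorphic vector field, the following are equivalent:
\begin{enumerate}
\item $\Omega$ contains a CSCK metric;
\item $(X,\Omega)$ is K-stable;
\item $\cX$ is parabolically stable for the weights $\alpha_j(\Omega)$ of \eqref{eq:weights}.
\end{enumerate}
If $\Omega$ is rational, the equivalence holds without any assumption on vector fields, with ``polystable'' in place of ``stable'' in $(2)$ and $(3)$.
\end{theointro}

\subsection{Parabolic ruled surfaces and iterated blowups}
The marked points $Q_1,\dots,Q_m\in\cX$ lie over distinct points $y_j\in\Sigma$. Given weights $\alpha_j\in(0,1)$, the slope of a holomorphic section $S$ is
\[
\parmu(S)=S^2+\sum_{Q_j\notin S}\alpha_j-\sum_{Q_j\in S}\alpha_j .
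\]
We call $\cX$ \emph{stable} if all slopes are positive. We call it \emph{polystable} if it is stable or has two disjoint sections of slope zero.

An \emph{iterated blowup} is obtained as follows. For each $j$, blow up $Q_j$. Then, a finite number of times (possibly zero), blow up a node of the fiber that lies on the last exceptional curve. The fiber over $y_j$ becomes a chain $C_0,\dots,C_n$, where $C_0$ and $C_n$ are the proper transforms of the old fiber and of the first exceptional curve. Write their total transforms as $\sum w_iC_i$ and $\sum v_iC_i$ respectively. Then $(v_0,w_0)=(0,1)$ and $(v_n,w_n)=(1,1)$, and blowing up a node inserts the sum of the two adjacent pairs. Thus $v_{i+1}w_i-v_iw_{i+1}=1$, and only $C_0$ and $C_n$ have multiplicity one.

If no node is blown up, we speak of an \emph{ordinary} blowup. Otherwise let $(p_j,q_j)$ be the pair of the last exceptional curve. We then recover the blowup that \cite{RS1,Rol} associate with the weight $p_j/q_j$.

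\subsection{The weights of a K\"ahler class}\label{sec:weights}
K\"ahler classes are always normalized by $\Omega\cdot F=1$. We write
\[
V=\Omega^2,\qquad \sigma=\frac{c_1(X)\cdot\Omega}{V}.
\]
For each $j$, cut $[0,1]$ into consecutive intervals of lengths $w_i\,\Omega\cdot C_i$, for $i=0,\dots,n$. Let $s_j(x)$ and $w_j(x)$ be the step functions equal to $v_i/w_i$ and $w_i$ on the $i$-th interval. Put
\begin{equation}\label{eq:weights}
\alpha_j(\Omega)=\frac{3}{3-\sigma}\int_0^1\Big(\big(1-2\sigma x(1-x)\big)s_j(x)+\frac{1-2x}{w_j(x)}\Big)dx,
\end{equation}
\[
\gamma_j(\Omega)=\int_0^1\Big(\frac1{w_j(x)}-(2x-1)s_j(x)\Big)dx,\qquad
\chi(\Omega)=2-2g-\sum_j(1-\gamma_j).
\]
Under (a) or (b), all $\alpha_j(\Omega)$ and $\gamma_j(\Omega)$ lie in $(0,1)$, by Lemma~\ref{lem:num}. We write $\parmu_\Omega$ for the slope with these weights. The inequality $\chi<2\min\gamma_j$ is Troyanov's condition \cite{Tro} for a curve with cone angles $2\pi\gamma_j$.

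For an ordinary blowup whose exceptional curves have areas $a_j$, the formula becomes
\[
\alpha_j(\Omega)=a_j+\frac{\sigma}{3-\sigma}\,a_j(1-a_j)(1-2a_j).
\]
At the \emph{orbifold classes} of \cite{Rol}, all the area of each singular fiber lies on its last exceptional curve. There we find $\alpha_j=p_j/q_j$ and $\gamma_j=1/q_j$.

\subsection{Scalar-flat metrics}
LeBrun and Singer conjectured the next statement for $g\ge2$ \cite[Conjecture 2]{LS}, and proved it in the presence of a circle action. Their conjecture is also discussed in \cite{RS1}.

\begin{corintro}\label{cor:B}
Let $X$ be the ordinary blowup of a geometrically ruled surface of genus $g\ge1$ at $m\ge1$ points of distinct fibers. A K\"ahler class with $c_1(X)\cdot\Omega=0$ contains a scalar-flat K\"ahler metric if and only if $\cX$ is polystable for the weights $a_j$. If $g=1$, every such class contains one.
\end{corintro}

\subsection{Near the boundary ray}
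In \cite{Rol}, $X$ is called \emph{basically} CSCK if all K\"ahler classes in some open cone containing $F$ contain CSCK metrics. It is called basically K-stable if all the rational ones are K-stable. Theorem A of \cite{Rol} asserts that both properties amount to stability for the weights $p_j/q_j$. That statement needs to be amended, because such a cone also contains classes whose relative areas are far from those of the orbifold classes (see Example~\ref{ex:counter}). The correct form is the following.

\begin{corintro}\label{cor:C}
For an iterated blowup of any genus with $m\ge1$, the following are equivalent:
\begin{enumerate}
\item $X$ is basically CSCK;
\item $X$ is basically K-stable;
\item $\cX$ is stable for every system of weights in $(0,1)^m$.
\end{enumerate}
\end{corintro}

The gluing argument of \cite{Rol} shows that stability for the weights $p_j/q_j$ gives CSCK metrics near the orbifold classes. For $V$ large, Theorem~\ref{theo:A} contains this in every genus. Indeed, stability is an open condition on the weights. If $g=0$, it also forces $m\ge3$, so that $2\gamma_j-\chi\ge1/q_j$ at the orbifold classes.

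\subsection{Comments and proof of Theorem \ref{theo:A}}
Some restriction on $\Omega$ is necessary (Remark~\ref{rmk:sharp}), but we do not claim that (a) and (b) are optimal. Strictly polystable irrational classes are not treated, apart from Corollary~\ref{cor:B}.

The analysis enters only through the valuative criterion of Li, Boucksom--Jonsson and Mesquita-Piccione--Witt Nystr\"om. Our task is to verify it for all divisorial measures. Formula \eqref{eq:beta} extends those of Ross--Thomas \cite{RT} and Dervan--Legendre \cite{DL}. Integrating Zariski decompositions along a curve is familiar from Okounkov bodies and from \cite{AZ}. The functional in Lemma~\ref{lem:local} is Donaldson's toric functional \cite{Don} on a half-strip; see \cite{Sze} for its relation to measures on segments, and \cite{LL} for varieties of complexity one. The chord used in \S\ref{sec:split} imitates the twists of \cite{His,Li}, although $X$ need not have any symmetry. The degeneration in \S\ref{sec:tc} is Rollin's.

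\begin{proof}[Proof of Theorem \ref{theo:A}]
For irrational classes, K-stability is understood as in \cite{DR,SD}. The implication $(1)\Rightarrow(2)$ is proved there when there are no vector fields, and in \cite{BDL} for rational classes. The implication $(2)\Rightarrow(3)$ follows from Proposition~\ref{prop:tc}. The main point is $(3)\Rightarrow(1)$, which is Theorem~\ref{theo:exist}.
\end{proof}

\section{Divisorial stability on a ruled surface}

Classes on $X$ are pulled back to blowups without change of notation. We write $A_X$ for the log discrepancy and $|\cdot|$ for Lebesgue measure.

\subsection{The valuative criterion}
Let $D_1,\dots,D_k$ be prime divisors, not necessarily distinct, on a smooth blowup $Y\to X$, and let $a_i$ be positive rational numbers. A \emph{divisorial measure} $\nu$ is a probability measure with mass $\xi_i$ at $a_i\,\ord_{D_i}$ and mass $\xi_0$ at the trivial valuation. For $b\in\mathbb R^{k+1}$, let $D_\lambda$ be the smallest divisor with $D_\lambda\ge a_i^{-1}(\lambda-b_i)_+D_i$ for all $i\ge1$. Put
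\[
E(b)=\min b+\frac1V\int_{\min b}^{b_0}\vol(\Omega-D_\lambda)\,d\lambda .
\]
The energy and the $\beta$-invariant of $\nu$ are
\[
\|\nu\|_\Omega=\max_b\Big(E(b)-\sum\xi_ib_i\Big),\qquad
\beta(\nu)=\sum_{i\ge1}\xi_ia_iA_X(D_i)+\frac d{ds}\Big|_{s=0}\|\nu\|_{\Omega+sK_X};
\]
see \cite{BJ1,BJ2,MW}. The derivative exists by \cite[Theorem A]{BJ2}.

If $\Omega$ is rational, vanishing along the divisors $D_\lambda$, for $\lambda\le b_0$, defines a \emph{divisorial filtration} $\cF$ of the section ring. Its Monge--Amp\`ere measure is the measure $\nu$ for which $b$ is a maximizer, and its Mabuchi invariant is $M^{\NA}(\cF)=\beta(\nu)$. The filtrations of normal test configurations, ample or not, are of this type.

\begin{theo}\label{theo:crit}
The class $\Omega$ contains a CSCK metric if one of the following holds for some $c>0$.
\begin{itemize}
\item[(i)] $\beta(\nu)\ge c\|\nu\|_\Omega$ for all divisorial measures $\nu$.
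\item[(ii)] $\Omega$ is rational, $\CC^*$ acts on $X$, and $M^{\NA}(\cF)\ge c\inf_\zeta J^{\NA}(\cF_\zeta)$ for all invariant divisorial filtrations. Here $\cF_\zeta$ is obtained by shifting the levels of $\cF$ by $\zeta\in\mathbb R$ times the weight of the action.
\end{itemize}
\end{theo}

For rational classes this is the main existence theorem of \cite{Li}, combined with \cite[Theorem D]{BJ2}. For irrational classes, (i) is Theorem A of \cite{MW} together with the valuative criterion proved there.

\subsection{Convex families}
A \emph{convex family} is a family $(Z_\lambda)_{0\le\lambda\le T}$ of effective real divisors on some $Y$ such that:
\begin{itemize}
\item $Z_0=0$, and the coefficients are continuous, convex and nondecreasing in $\lambda$;
\item $M_\lambda=\Omega-Z_\lambda$ is nef.
\end{itemize}
For $Z$ effective with $M=\Omega-Z$ nef, put
\[
I(Z)=(K_Y+Z_\red)\cdot M+\sigma M^2 .
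\]
An exceptional curve $C\not\subset Z$ has $0\le M\cdot C=-Z\cdot C\le0$. Therefore
\begin{equation}\label{eq:I}
I(Z)=\Big(K_X+\sum_{D\subset Z}A_X(D)D\Big)\cdot M+\sigma M^2 .
\end{equation}
For a convex family we set
\[
B=\int_0^TI(Z_\lambda)\,d\lambda,\qquad \rho(\lambda)=1-\frac{M_\lambda^2}V,\qquad J=\int_0^T\rho\,d\lambda .
\]

\begin{prop}\label{prop:beta}
Each divisorial measure $\nu$, with a maximizer $b$, determines a convex family such that
\begin{equation}\label{eq:beta}
\beta(\nu)=\frac{2B}V,\qquad \|\nu\|_\Omega\le2J .
\end{equation}
If $\Omega$ is rational, then $J=J^{\NA}(\cF)$.
\end{prop}

\begin{proof}
Translate $b$ so that $\min b=0$. Let $T$ be the supremum of the $\lambda\le b_0$ for which $\Omega-D_\lambda$ is big. Let $M_\lambda$ be the positive part of the Zariski decomposition of $\Omega-D_\lambda$. Then $M_\lambda=\Omega-Z_\lambda$, where $Z_\lambda$ is the smallest divisor $\ge D_\lambda$ with $\Omega-Z_\lambda$ nef. Hence $Z_\lambda$ is convex and nondecreasing. It extends continuously to $\lambda=T$. Also $J=T-E(b)$, which is $J^{\NA}(\cF)$.

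The differential of $\vol$ at $\Omega-D_\lambda$ is $2M_\lambda$. The equations $\xi_i=\partial E/\partial b_i$ thus give
\[
\sum_{i\ge1}\xi_ia_iA_X(D_i)=\frac2V\int_0^T\sum_{D\subset D_\lambda}A_X(D)\,D\cdot M_\lambda\,d\lambda .
\]
We may sum over $D\subset Z_\lambda$ instead, since $M_\lambda$ is orthogonal to the negative part.

Keep $b$ fixed and replace $\Omega$ by $\Omega+sK_X$. The function $E(b)-\sum\xi_ib_i$ bounds the energy from below, with equality at $s=0$. The two functions therefore have the same derivative at $s=0$, namely $\frac2V\int_0^T(K_X\cdot M_\lambda+\sigma M_\lambda^2)d\lambda$. With \eqref{eq:I}, this gives the first formula.

Finally, $E$ is homogeneous of degree one in $(a,b)$. Euler's identity gives $\|\nu\|_\Omega=\frac2V\int_0^TM_\lambda\cdot Z_\lambda\,d\lambda$, and $M\cdot Z=M\cdot\Omega-M^2\le V-M^2$.
\end{proof}

\subsection{Elementary estimates}
By the Hodge index theorem, $r(\lambda)=1-(M_\lambda^2/V)^{1/2}$ is convex. Note that $r\le\rho\le2r$.

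\begin{lemma}\label{lem:convex}
Let $r:[0,T]\to[0,1]$ be continuous and convex, with $r(0)=0$. For $0<a<1$,
\[
|\{r>a\}|\le\frac{2(1-a)}{a^2}\int_{\{r\le a\}}r .
\]
\end{lemma}

\begin{proof}
Suppose that $\{r>a\}=(\lambda,\lambda+l]$ with $l>0$. Convexity gives $r(\lambda-s)\ge a-(1-a)s/l$. The triangle under this line has area $a^2l/(2-2a)$. It lies over $[0,\lambda]$ because $r(0)=0$.
\end{proof}

\begin{lemma}\label{lem:small}
There is $a\in(0,1)$, depending only on $(X,\Omega)$, such that $I(Z_\lambda)\ge r(\lambda)$ whenever $r(\lambda)\le a$.
\end{lemma}

\begin{proof}
Drop $\lambda$ from the notation, and suppose that $\delta=V-M^2=Z\cdot\Omega+Z\cdot M$ is small. Let $D$ have coefficient $z$ in $Z$, and let $p\in X$ be a point of its center. Izumi's inequality $\ord_D\le A_X(D)\,\mathrm{mult}_p$ gives
\[
M^2\le\vol(\Omega-zD)\le V-\min\{z/A_X(D),\eta\}^2,
\]
where $\eta>0$ is a lower bound for the Seshadri constants of $\Omega$. So $z\le A_X(D)\sqrt\delta$.

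The Hodge index theorem gives $Z^2\le(Z\cdot\Omega)^2/V\le Z\cdot\Omega/2$. Hence $Z\cdot M\ge Z\cdot\Omega/2$, and $Z\cdot M\ge\delta/3$. Moreover $K_X\cdot M+\sigma M^2=-K_X\cdot Z-\sigma\delta$, and $|K_X\cdot Z|\le C\,\Omega\cdot Z\le C\delta$ because $\Omega$ is ample on $X$. By \eqref{eq:I}, $I(Z)\ge\sqrt\delta/3-C'\delta$, and the lemma follows.
\end{proof}

The next lemma is a special case of the known positivity of relative log canonical divisors. We include a direct proof.

\begin{lemma}\label{lem:multi}
If $Z_\red\cdot F\ge2$, then $I(Z)\ge(2g-2)M\cdot F+\sigma M^2$.
\end{lemma}

\begin{proof}
Let $H$ be the horizontal part of $Z_\red$, and let $e=H\cdot F$. As $M$ is nef, it suffices to show that a multiple of $K_{Y/\Sigma}+H$ is effective. In a coordinate $z$ on the generic fiber, $H$ consists of distinct points $z_1,\dots,z_e$, defined over a finite Galois extension of $\CC(\Sigma)$. The product of relative differentials
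\[
\psi=\prod_{i\ne k}d\log\frac{z-z_i}{z-z_k}
\]
is Galois invariant. So it is a rational section of $e(e-1)K_{Y/\Sigma}$. Its only horizontal pole is $H$, with order $2(e-1)\le e(e-1)$.

Let $C$ be a vertical curve, and let $t$ be a local parameter at its image in $\Sigma$. A wedge product of two logarithmic differentials has at most a simple pole along any curve. The property of having a logarithmic pole can be checked on a finite cover. Thus $\psi\otimes(dt/t)^{e(e-1)}$ has a pole of order at most $e(e-1)$ along $C$. Since $t$ vanishes on $C$, the section $\psi$ is regular along $C$.
\end{proof}

We also record that
\begin{equation}\label{eq:hodge}
M^2\le2V\,M\cdot F\qquad\text{if } M\cdot F\ge0\text{ and }M\cdot\Omega\le V .
\end{equation}
Indeed, $M-(M\cdot F)\Omega$ is orthogonal to $F$, so its square is nonpositive.

\section{Zariski decompositions along a section}

\subsection{The profile of a section}
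Fix a section $S$, and keep this name for its proper transforms. In $X$ it meets $C_n$ if $Q_j\in S$, and $C_0$ otherwise. In the first case we reverse the chain, so that $S$ always meets $C_0$. This replaces $s_j(x)$ and $w_j(x)$ by $1-s_j(1-x)$ and $w_j(1-x)$. It changes $\alpha_j(\Omega)$ to $1-\alpha_j(\Omega)$ and leaves $\gamma_j$ unchanged. With this convention, and with $S^2$ computed on $X$,
\[
\parmu_\Omega(S)=S^2+\sum_j\alpha_j(\Omega).
\]
Index the step functions by $y\in\Sigma$, with $s_y=0$ and $w_y=\gamma_y=1$ at unmarked points. Put
\[
f_y(x)=\int_0^xs_y,\qquad d(x)=\Omega\cdot S-xS^2-\sum_yf_y(x),\qquad
\kappa=2g-2+\sum_y\Big(1-\frac1{w_y}\Big).
\]

Let $Z$ be an effective vertical divisor on $Y$, and let $x\in[0,1]$. Consider the vertical divisors $W\ge Z$ such that $\Omega-xS-W$ is nonnegative on all vertical curves. They exist, and they are stable under taking coefficientwise minima. Let $W_Z(x)$ be the smallest one, and put
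\[
M_Z(x)=\Omega-xS-W_Z(x),\qquad d_Z(x)=M_Z(x)\cdot S .
\]
By minimality, $W_Z(x)$ is convex in $(Z,x)$ and nondecreasing in both variables. It is continuous, being the solution of a linear program. If $C$ is vertical and $M_Z(x)\cdot C>0$, then $C$ has the same coefficient in $W_Z(x)$ as in $Z$. Let $u_y(x)\ge0$ be the intersection number of $S$ with the part of $W_Z(x)-W_0(x)$ lying over $y$.

\begin{lemma}\label{lem:profile}
We have $d_Z=d-\sum_yu_y$, and each $f_y(x)+u_y(x)$ is convex in $(Z,x)$. Moreover $M_Z(1)\equiv d_Z(1)F$, and
\begin{align*}
M_Z(x)^2&=2\int_x^1d_Z,\\
(K_Y+S+Z_\red)\cdot M_Z(x)&\ge-d_Z(1)+\int_x^1\Big(\kappa+\sum_y\frac{\one_{\{u_y>0\}}}{w_y}\Big),
\end{align*}
with equality if $Z=0$.
\end{lemma}

\begin{proof}
The class $M_Z(1)$ has degree zero on $F$, hence on every vertical curve. So it equals $d_Z(1)F$.

For $x<1$, take the vertical curves orthogonal to $M_Z(x)$, and let $\Gamma$ be the union of those connected components of this set that meet $S$. It is negative definite. Let $Y\to Y'$ be its contraction, and let $\bar S$ be the pullback of $S\subset Y'$. For small $\delta>0$, the class $M_Z(x)-\delta\bar S$ is nonnegative on vertical curves, and by negative definiteness it equals $M_Z(x+\delta)$. Thus $M_Z$ is piecewise affine, with derivative $-\bar S$. Since $M_Z\cdot\bar S=d_Z$, the formula for $M_Z^2$ follows.

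By adjunction on $Y'$,
\[
(K_Y+S+Z_\red)\cdot\bar S=2g-2+\sum_yk_y .
\]
Here $\sum k_y\,y$ is the different on $S$ of the image $Z'$ of $Z_\red$ \cite[Chapter 4]{Kol}. It remains to compute $d_0$ and to estimate $k_y$.

\emph{The case $Z=0$.} The class $M_0(x)$ is pulled back from $X$, so we compute on $X$. Suppose that the part of $\Gamma$ over $y$ is $C_0\cup\dots\cup C_{i-1}$. The part of $\bar S$ over $y$ is then
\[
\sum_{k<i}\Big(\frac{v_i}{w_i}w_k-v_k\Big)C_k ,
\]
as one checks by intersecting with $C_0,\dots,C_{i-1}$. It follows that $\bar S\cdot C_i=1/w_i$, so $C_i$ joins $\Gamma$ after a time $w_i\,\Omega\cdot C_i$. Hence this description holds exactly on the $i$-th interval of \S\ref{sec:weights}. There the fiber contributes $v_i/w_i$ to $\bar S\cdot S$, which proves $d_0=d$. The contracted chain is a cyclic quotient singularity of order $w_i$, so $k_y=1-1/w_y(x)$. On $Y$, the part of $W_0(x)\cdot S$ over $y$ differs from $f_y(x)$ by a linear function of $x$. This gives the convexity of $f_y+u_y$.

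\emph{The general case.} If $Z'$ passes through the point of $S$ over $y$, the pair $(Y',S+Z')$ is not plt there. Inversion of adjunction \cite[Theorem 4.9]{Kol} gives $k_y\ge1$.

Suppose that it does not. Let $\Gamma_y$ be the part of $\Gamma$ over $y$. Call \emph{neighbors} the other curves over $y$ that meet $S\cup\Gamma_y$. A neighbor has positive degree for $M_Z(x)$ and is not in $Z$. So it is not in $W_Z(x)$, nor in the effective divisor $R=W_Z(x)-W_0(x)$. For $C\subset\Gamma_y$ we have $R\cdot C=M_0(x)\cdot C\ge0$. By negative definiteness, $R$ contains no curve of $\Gamma_y$ either. Hence $u_y(x)=0$. Furthermore $M_0(x)=M_Z(x)+R$ vanishes on the curves of $\Gamma_y$ and is positive on the neighbors. So $\Gamma_y$ is the same as for $Z=0$, and $k_y=1-1/w_y(x)$.

In both situations $k_y\ge1-1/w_y+\one_{\{u_y>0\}}/w_y$. We integrate from $x$ to $1$ and use $(K_Y+S+Z_\red)\cdot F=-1$.
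\end{proof}

\subsection{Numerical consequences}
Write $N(h)=h(0)+h(1)-2\int_0^1h=\int_0^1(2x-1)h'$. This is nonnegative when $h$ is convex.

There is $\vartheta<1$, depending only on $X$, such that each fiber admits a number $s_*$ with
\begin{equation}\label{eq:farey}
|s_y(x)-s_*|\le\vartheta/w_y(x)\qquad\text{for all }x .
\end{equation}
Take $s_*=0$ for a smooth fiber and $s_*=1/2$ for an ordinary blowup. Otherwise take for $s_*$ the ratio $v/w$ of the last exceptional curve. The inequality $|v_i/w_i-s_*|<1/w_i$ is clear for $i=0$ and $i=n$. When another curve $C_i$ is created, the ratios of the two adjacent curves are within $1/w_i$ of $v_i/w_i$. All later ratios lie strictly between those two. This proves \eqref{eq:farey}.

\begin{lemma}\label{lem:num}
We have $c\le\gamma_j<1$, with $c>0$ depending only on $X$, and $\sigma=1+\chi/V$. In particular $\sigma<1$ if $g\ge1$. If $g\ge1$ or $V$ is large, then $0<\alpha_j(\Omega)<1$. Finally,
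\begin{equation}\label{eq:zero}
\int_0^1(\kappa+2\sigma d)\,dx=d(0)+d(1),
\end{equation}
\begin{equation}\label{eq:theta}
\Theta:=\int_0^1x(\kappa+2\sigma d)\,dx-d(1)=\frac12\Big(1-\frac\sigma3\Big)\parmu_\Omega(S).
\end{equation}
\end{lemma}

\begin{proof}
We have $\gamma_j=\int dx/w_j-N(f_j)$. Since $f_j$ is convex and not affine, $N(f_j)>0$. By \eqref{eq:farey}, $N(f_j)=\int(2x-1)(s_j-s_*)\le\vartheta\int dx/w_j$. This bounds $\gamma_j$.

Lemma~\ref{lem:profile} with $Z=0$ and $x=0$ gives $V=2\int d$ and $\sigma V=d(0)+d(1)-\int\kappa$. This is \eqref{eq:zero}. It also gives $(\sigma-1)V=N(d)-\int\kappa=\chi$. By \eqref{eq:zero} and an integration by parts,
\[
2\Theta=\int_0^1\big(1-2\sigma x(1-x)\big)(-d')\,dx+\int_0^1(2x-1)\kappa\,dx .
\]
Substituting $-d'=S^2+\sum s_j$ gives \eqref{eq:theta}.

For the weights, put $a=\Omega\cdot C_0$, $\eta=(\sigma-1)_+$ and $w_*=\max w_i$. The integrand of \eqref{eq:weights} is $1-2x$ on $[0,a]$. On $[a,1]$ we have $s_j\ge1/w_j$, so it is at least $2(1-x)(1-x-\eta)/w_j$. The integral is therefore at least
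\[
a(1-a)+(1-a)^2\Big(\frac{2(1-a)}{3w_*}-\eta\Big).
\]
If $\eta<1/(3w_*)$, this is positive, as one sees separately for $a\ge1/2$ and $a\le1/2$. So $\alpha_j>0$, and reversing the chain gives $\alpha_j<1$.
\end{proof}

\subsection{An inequality on each fiber}
Fix a fiber and drop the index $y$.

\begin{lemma}\label{lem:local}
Let $h_\theta(x)$ be continuous and convex in $(\theta,x)\in[0,\infty)\times[0,1]$. Assume that it is nonincreasing in $\theta$ and equal to $f(x)$ for large $\theta$. Put
\[
U=\int_0^\infty\!\!\int_0^1(h_\theta-f)\,dx\,d\theta,\qquad
\Lambda=\int_0^\infty\Big(\int_{\{h_\theta>f\}}\frac{dx}w+N(h_\theta-f)\Big)d\theta .
\]
Then $\Lambda\ge0$. If $\int(h_0-f)\le V/2$, then $\Lambda\ge(4\gamma-o(1))\,U/V$ as $V\to\infty$, where the error term depends only on $X$ and $V$.
\end{lemma}

\begin{proof}
On $P=\{(x,t):0\le x\le1,\ t\ge f(x)\}$, consider $G(x,t)=\min\{\theta:h_\theta(x)\le t\}$. It is convex and nonnegative, with bounded support. By Fubini's theorem,
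\[
\Lambda=\int_0^1G(x,f(x))\frac{dx}w+\int_{\partial P\cap\{x=0,1\}}G\,dt-2\int_PG .
\]
Slice $P$ by the lines $t=s_*x+\mathrm{const}$. Each slice projects to an interval of length at most $1$ in $x$. So $2\int G\,dx$ along it is at most the sum of the values of $G$ at its two ends. The transverse measure $|d(t-s_*x)|$ is $dt$ on the two vertical sides of $P$. On the graph of $f$ it is at most $\vartheta\,dx/w$, by \eqref{eq:farey}. Hence
\begin{equation}\label{eq:slice}
\Lambda\ge(1-\vartheta)\int_0^1G(x,f(x))\frac{dx}w\ge c\int_0^\infty|\{h_\theta>f\}|\,d\theta .
\end{equation}

For the second assertion, let $\theta_0$ be the least $\theta$ with $\max(h_\theta-f)\le\sqrt V$. Split $U=U'+U''$ and $\Lambda=\Lambda'+\Lambda''$ into the integrals over $\theta<\theta_0$ and $\theta>\theta_0$. Applying \eqref{eq:slice} to $h_{\theta_0+\theta}$ gives $\Lambda''\ge c\,U''/\sqrt V$.

Let $\theta<\theta_0$, and put $h=h_\theta$ and $p=|\{h=f\}|$. The integrand of $\Lambda$ is at least $\gamma+N(h)-p$. The convex function $h\ge0$ exceeds $\sqrt V$ at an endpoint, say at $x=1$; the other case is symmetric. If $p>0$, there is $x\ge p$ with $h(x)=f(x)\le1$. The chord of $h$ has height at least $p\sqrt V$ at this point. Since $N(h)$ is twice the area between $h$ and its chord, $N(h)\ge\max\{0,p\sqrt V-1\}$. So $N(h)-p\ge-V^{-1/2}$, and $\Lambda'\ge(\gamma-V^{-1/2})\theta_0$.

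On the other hand, $\int(h_\theta-f)$ is convex in $\theta$, so $U'\le\theta_0(V+2\sqrt V)/4$. The three estimates give the result.
\end{proof}

\section{Unstable parabolic ruled surfaces and test configurations}\label{sec:tc}

\begin{prop}\label{prop:tc}
Assume that \textup{(a)} holds or that $V$ is large. Let $S$ be a section with $\parmu_\Omega(S)\le0$. Then $(X,\Omega)$ has a test configuration of positive norm whose Donaldson--Futaki invariant is a positive multiple of $\parmu_\Omega(S)$. If this test configuration is a product and $\parmu_\Omega(S)=0$, then $\cX$ is polystable.
\end{prop}

\begin{proof}
We first show that $d(1)>0$. Since $S^2\le\parmu_\Omega(S)\le0$, we have $-d'\le m$, so $d(1)\ge V/2-m$. This settles the case of large $V$. Now assume (a), and suppose that $d(1)\le0$. By Lemma~\ref{lem:profile}, $\Theta=\int_0^1\varphi$, where
\[
\varphi(x)=-d(1)+\int_x^1\kappa+\sigma M_0(x)^2 .
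\]
If $\sigma\le0$, then $\varphi\ge0$ by (a) and \eqref{eq:hodge}, while $\varphi(0)=d(0)>0$. If $0<\sigma<1$, we use that $d$ is concave and $d(0)>0$, so that $d>d(1)$ on $[0,1)$. This gives $\Theta>(\sigma-1)d(1)\ge0$. In both cases $\Theta>0$, which contradicts \eqref{eq:theta}.

We now use the family built in \cite[\S3]{Rol}. The section $S$ presents the rank two bundle underlying $\cX$ as an extension of line bundles. Scaling the extension class to zero degenerates $\cX$ to the projective completion of the normal bundle of $S$. The marked points move in this family, and the iterated blowups are performed simultaneously. One obtains a smooth $\CC^*$-equivariant family over $\CC$ with general fiber $X$. The section $S$ and all the components of the fibers extend across it, and its central fiber $X_0$ induces the valuation $\ord_S$.

On $X_0$, as on $X$, we have $\Omega\equiv S+W_0(1)+d(1)F$. This class is positive on $S$ and on vertical curves. It is positive on all other curves because $d(1)>0$. So $\Omega$ is K\"ahler on $X_0$, and the family is a test configuration. Its norm is positive because $\CC^*$ acts nontrivially on $X_0$.

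The class $M_0(x)\equiv(1-x)S+(W_0(1)-W_0(x))+d(1)F$ is nef, since its degree on $S$ is $d(x)>0$. Thus the convex family of $\ord_S$ is $Z_x=xS+W_0(x)$, for $0\le x\le1$, and $I(Z_x)=\varphi(x)$. As $X_0$ is reduced, the Donaldson--Futaki invariant is, up to a positive normalization,
\[
\beta(\delta_{\ord_S})=\frac{2\Theta}V=\frac1V\Big(1-\frac\sigma3\Big)\parmu_\Omega(S).
\]
This holds for rational classes by Proposition~\ref{prop:beta}, and for all classes by continuity.

If the configuration is a product, it comes from a $\CC^*$-action on $X$ that preserves each fiber and fixes $S$. This action descends to $\cX$ and fixes the marked points. They therefore lie on the two disjoint fixed sections, which consequently have opposite slopes.
\end{proof}

\section{Existence of CSCK metrics}

Throughout this section we assume (a) or (b). In case (b), $V_0$ is taken as large as needed.

\subsection{Splitting a convex family}\label{sec:split}
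Let $(Z_\lambda)$ be a convex family, and let $\lambda_1$ be the largest $\lambda$ for which $Z_\lambda$ is vertical. If the horizontal part of $Z_\lambda$ is supported on a single section for $\lambda$ slightly larger than $\lambda_1$, call that section $S$. Otherwise choose any section $S$. Let $x(\lambda)$ be the coefficient of $S$ in $Z_\lambda$.

Applying Lemma~\ref{lem:profile} to the vertical part of $Z_\lambda$ defines functions on $[0,T]\times[0,1]$,
\[
u_y(\lambda,x),\qquad u=\sum_yu_y,\qquad d(\lambda,x)=d(x)-u(\lambda,x).
\]
The function $d(\lambda,x)$ is concave, and nonincreasing in $\lambda$. Let $H_\lambda$ be the horizontal part of $Z_\lambda-x(\lambda)S$. The class $M_\lambda+H_\lambda$ is already nonnegative on vertical curves, so
\begin{equation}\label{eq:dpos}
d(\lambda,x(\lambda))=(M_\lambda+H_\lambda)\cdot S\ge0 .
\end{equation}

Let $\lambda_2$ be the largest $\lambda\ge\lambda_1$ with $H_\lambda=0$ and $d(\lambda,1)\ge0$. If there is none, put $\lambda_2=\lambda_1$. Set $\tau=\lambda_2-\lambda_1$.

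For $\lambda>\lambda_2$ there are two possibilities. Either $(Z_\lambda)_\red\cdot F\ge2$, or the horizontal part of $Z_\lambda$ has support $S$ and $d(\lambda,1)<0$. Lemmas~\ref{lem:multi} and \ref{lem:profile} give, in the respective cases,
\begin{equation}\label{eq:late}
I(Z_\lambda)\ge(2g-2)M_\lambda\cdot F+\sigma M_\lambda^2\qquad(\lambda>\lambda_2).
\end{equation}

The set $\cD=\{(\lambda,x):0\le\lambda\le\lambda_2,\ x(\lambda)\le x\le1\}$ is convex and contains $(\lambda_1,0)$ and $(\lambda_2,1)$. So it contains the trapezoid $\cT=\{0\le\lambda\le\lambda_1+\tau x\}$. If $\tau=0$, then $\cD=\cT$. If $\tau>0$, then
\begin{equation}\label{eq:dbound}
0\le d(\lambda,x)\le d(x)\le V\qquad\text{on }\cD .
\end{equation}
The first inequality follows from \eqref{eq:dpos}, from $d(\lambda,1)\ge0$ and from concavity. The last one holds because $d$ is then concave and nonnegative, with integral $V/2$.

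For each $y$, Lemma~\ref{lem:local} applies to
\[
h_\theta(x)=f_y(x)+u_y\big((\lambda_1+\tau x-\theta)_+,x\big),
\]
and defines $\Lambda_y$ and $U_y=\iint_\cT u_y$. For $\lambda\le\lambda_1$ we have $2\int_0^1u(\lambda,x)dx=V-M_\lambda^2$. Hence
\begin{equation}\label{eq:U}
\sum_yU_y\ge\frac V2\int_0^{\lambda_1}\rho .
\end{equation}
We also have $\int(h_0-f_y)\le V/2$. For $\tau=0$ this follows from the same identity, and for $\tau>0$ it follows from \eqref{eq:dbound}.

\begin{lemma}\label{lem:split}
With $\Theta$ as in \eqref{eq:theta},
\[
\int_0^{\lambda_2}I(Z_\lambda)\,d\lambda\ge\tau\Theta+\sum_y\big(\Lambda_y+2(1-\sigma)U_y\big)+\iint_{\cD\setminus\cT}\big(2g-2+2\sigma d(\lambda,x)\big).
\]
\end{lemma}

\begin{proof}
The curve $S$ lies in $Z_\lambda$ exactly when $\lambda>\lambda_1$. For $\lambda\le\lambda_1$ we must therefore subtract $S\cdot M_\lambda=d(\lambda,0)$ from the expression in Lemma~\ref{lem:profile}. So the left-hand side is at least
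\[
\iint_\cD\Big(\kappa+\sum_y\frac{\one_{\{u_y>0\}}}{w_y}+2\sigma d(\lambda,x)\Big)
-\int_0^{\lambda_1}d(\lambda,0)\,d\lambda-\int_0^{\lambda_2}d(\lambda,1)\,d\lambda .
\]
On $\cD\setminus\cT$, the integrand is at least $2g-2+2\sigma d(\lambda,x)$. On $\cT$ and in the two boundary integrals, substitute $d(\lambda,x)=d(x)-\sum u_y$. The terms involving $u_y$ add up to $\Lambda_y+2(1-\sigma)U_y$. The remaining terms are
\[
\int_0^1(\lambda_1+\tau x)(\kappa+2\sigma d)\,dx-\lambda_1d(0)-\lambda_2d(1),
\]
which is $\tau\Theta$ by \eqref{eq:zero}.
\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop:key}
Suppose that $\parmu_\Omega\ge0$ on all sections. There are constants $c,C>0$ such that every convex family satisfies
\[
B\ge c\,\tau\,\parmu_\Omega(S)\qquad\text{and}\qquad B\ge cJ-C\tau .
\]
\end{prop}

\begin{proof}[Proof in case \textup{(a)}]
We have $\sigma V\ge1-g$. By \eqref{eq:dbound}, the integral over $\cD\setminus\cT$ in Lemma~\ref{lem:split} is nonnegative. By \eqref{eq:late} and \eqref{eq:hodge}, $I(Z_\lambda)\ge0$ for $\lambda>\lambda_2$. Since $\Lambda_y\ge0$ and $\sigma<1$, we obtain from \eqref{eq:U} that
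\[
B\ge\tau\Theta+(1-\sigma)V\int_0^{\lambda_1}\rho+\int_{\lambda_2}^TI(Z_\lambda)\,d\lambda ,
\]
and the three terms are nonnegative. The first inequality follows from \eqref{eq:theta}. With $a$ as in Lemma~\ref{lem:small}, we also get $B+\tau\ge c\int_{\{r\le a\}}r$. By Lemma~\ref{lem:convex}, the last integral bounds a fixed positive multiple of $J$.
\end{proof}

\begin{proof}[Proof in case \textup{(b)}]
Here the constants depend only on $X$ and $\epsilon$. We may assume that $|\sigma-1|\le1/2$. By Lemmas~\ref{lem:num} and \ref{lem:local},
\[
\Lambda_y+2(1-\sigma)U_y\ge(4\gamma_y-2\chi-o(1))\frac{U_y}V\ge\frac\epsilon V\,U_y .
\]
Lemma~\ref{lem:split} and \eqref{eq:late} then give
\begin{equation}\label{eq:g0}
\begin{split}
B\ge{}&\frac\tau4\parmu_\Omega(S)+\frac\epsilon V\iint_\cT u+\iint_{\cD\setminus\cT}\big(d(\lambda,x)-2\big)\\
&+\int_{\lambda_2}^T\Big(\frac{M_\lambda^2}2-2M_\lambda\cdot F\Big)d\lambda .
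\end{split}
\end{equation}

The third term is at least $-2\tau$. The last integrand is at least $\rho$ where $M_\lambda^2\ge6$, and at least $\rho-3$ elsewhere. Lemma~\ref{lem:convex} gives $|\{M_\lambda^2<6\}|\le CV^{-1/2}J$. Using \eqref{eq:U}, we find
\[
B\ge\frac\tau4\parmu_\Omega(S)-3\tau+\Big(\frac\epsilon2-CV^{-1/2}\Big)J .
\]
For large $V$ this proves the second inequality. It also proves the first one if $\tau=0$ or $\parmu_\Omega(S)\ge24$.

Suppose now that $\tau>0$ and $\parmu_\Omega(S)<24$. Then $|d'|\le C$, so $V/3\le d(x)\le V$. Put $U=\iint_\cD u$. On $\cD$ we have $u\le V$, so
\[
d(\lambda,x)-2\ge\frac\epsilon Vu-3\cdot\one_{\{d(\lambda,x)<3\}} .
\]
Apply Lemma~\ref{lem:convex} to $\lambda\mapsto u(\lambda,x)/d(x)$ for each $x$. It shows that the subset of $\cD$ where $d(\lambda,x)<3$ has area at most $CU/V^2$. The two middle terms of \eqref{eq:g0} thus add up to at least $(\epsilon/V-C/V^2)U$. It remains to show that the last term is at least $-CU/V^2$.

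Put $l=T-\lambda_2$ and $\delta=1-x(\lambda_2)$. For $\lambda\ge\lambda_2$ we have $M_\lambda\cdot F\le\delta$. Since $(M_\lambda^2)^{1/2}$ is concave, the last term is at least $l(M_{\lambda_2}^2/6-2\delta)$. We may thus assume that $l>0$ and $M_{\lambda_2}^2<12\delta$. On $[x(\lambda_2),1]$, the function $d(\lambda_2,\cdot)$ is then concave and nonnegative, with integral less than $6\delta$. So it is at most $12$.

Let $x\in[x(\lambda_2),1]$ and $0\le s\le\lambda_2$. The segment from $(\lambda_2-s,x)$ to $(T,x(T))$ crosses $\{\lambda_2\}\times[x(\lambda_2),1]$. Concavity and \eqref{eq:dpos} give
\[
d(\lambda_2-s,x)\le12(1+s/l).
\]
Taking $s=\lambda_2$ shows that $\lambda_2\ge Vl/100$. For $s\le Vl/100$, the same inequality gives $u(\lambda_2-s,x)\ge V/6$. Hence $U\ge\delta lV^2/600$. The last term of \eqref{eq:g0} is at least $-2\delta l$, so it is at least $-CU/V^2$, as required.
\end{proof}

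\subsection{Conclusion}

\begin{theo}\label{theo:exist}
If $\cX$ is stable for the weights $\alpha_j(\Omega)$, then $(X,\Omega)$ is uniformly K-stable and $\Omega$ contains a CSCK metric. If $\cX$ is polystable and $\Omega$ is rational, then $\Omega$ contains a CSCK metric.
\end{theo}

\begin{proof}
The slopes of sections form a closed discrete subset of $\mathbb R$. In the stable case they therefore have a positive lower bound. The two inequalities of Proposition~\ref{prop:key} combine to give $B\ge c'J$. We conclude by Proposition~\ref{prop:beta} and Theorem~\ref{theo:crit}(i).

Suppose now that $S_\pm$ are disjoint sections of slope zero. On $\cX$, any section $S\ne S_+$ satisfies $S^2+S_+^2=2S\cdot S_+$, and so
\[
\parmu_\Omega(S)=2S\cdot S_++2\sum_{Q_j\notin S\cup S_+}\alpha_j-2\sum_{Q_j\in S\cap S_+}\alpha_j\ge0 .
\]
Thus Proposition~\ref{prop:key} applies. Taking $S=S_-$ shows that all marked points lie on $S_+\cup S_-$. The $\CC^*$-action fixing $S_\pm$ therefore lifts to $X$. The test configuration that Proposition~\ref{prop:tc} attaches to $S_+$ is the product configuration of this action, so the Futaki invariant vanishes.

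Let $\cF$ be an invariant divisorial filtration. The horizontal components of its convex family are invariant, so they are among $S_\pm$. Let $\lambda_\pm$ be the largest $\lambda$ with $S_\pm\not\subset Z_\lambda$. Then $\tau\le|\lambda_+-\lambda_-|$.

Up to a common translation, $\lambda_\pm$ is the supremum of the numbers $\lambda$ such that some section of some $k\Omega$ has level $k\lambda$ and does not vanish identically on $S_\pm$. Indeed, such a section forces $S_\pm\not\subset Z_\lambda$. Conversely, for $0<\lambda<\lambda_\pm$ put $t=\lambda/\lambda_\pm$. The class $\Omega-D_\lambda$ is the sum of $(1-t)\Omega+tM_{\lambda_\pm}$ and an effective divisor not containing $S_\pm$. Since $\Omega$ is ample on $X$, the required sections exist.

These sections can be taken to be eigenvectors. Their weights are then $k$ times the weight of the action over $S_\pm$, and these two weights differ by $\Omega\cdot F=1$. Replacing $\cF$ by $\cF_\zeta$ thus changes $\lambda_+-\lambda_-$ by $\pm\zeta$.

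For rational $\zeta$, the filtration $\cF_\zeta$ is again divisorial. It has the same Mabuchi invariant as $\cF$, because the Futaki invariant vanishes \cite{Li}. We can choose such a $\zeta$ with $\tau$ arbitrarily small. The second inequality of Proposition~\ref{prop:key} then gives $M^{\NA}(\cF)\ge c'\inf_\zeta J^{\NA}(\cF_\zeta)$, and Theorem~\ref{theo:crit}(ii) applies.
\end{proof}

\section{Applications and examples}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Here $\sigma=0$, so (a) holds and $\alpha_j(\Omega)=a_j$. If $g=1$, then $\kappa=0$. Formulas \eqref{eq:zero} and \eqref{eq:theta} give $\parmu_\Omega(S)=2\,\Omega\cdot S>0$, and Theorem~\ref{theo:exist} applies.

Let $g\ge2$. Stability gives a metric by Theorem~\ref{theo:exist}. A metric gives stability by Theorem~\ref{theo:A} if there are no vector fields. Two cases remain: $\cX$ is polystable but not stable, or $X$ has both a scalar-flat metric and a nontrivial vector field. In the first case $X$ has a holomorphic circle action. It has one in the second case too, by the Matsushima--Lichnerowicz theorem. The equivalence is then \cite[Corollary 3.9]{LS}.
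\end{proof}

\begin{example}
Rollin and Singer \cite{RS1} asked whether a three-point blowup of $\Sigma\times\PP^1$, with $\Sigma$ elliptic, can carry a scalar-flat K\"ahler metric. It can. Take three points with distinct coordinates in both factors. Let $H$ be the class of a constant section, and let $E_j$ be the exceptional curves. The class
\[
\Omega=\tfrac13\sum_j(H-E_j)+\tfrac12F
\]
is positive on the curves $H-E_j$ and on vertical curves, hence on all curves, and $\Omega^2=2/3$. So it is K\"ahler. It is orthogonal to $c_1(X)=2H-\sum E_j$, and Corollary~\ref{cor:B} applies.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Assume (1) or (2). The rational K\"ahler classes in some open cone around $F$ are then K-semistable. Take a rational relatively ample class $\omega$ that puts almost all the area of each singular fiber on a prescribed end of the chain. Let $\Omega=\omega+kF$, with $k$ a large integer. The weights of $\Omega$ are as close as we wish to a prescribed vertex of $[0,1]^m$, and $\parmu_\Omega\ge0$ by Proposition~\ref{prop:tc}. The slope of a section is a nonconstant affine function of the weights. It is nonnegative at the vertices, so it is positive on the open cube. This is (3).

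Assume (3). The slopes at a vertex of the cube are the self-intersections of the sections of an elementary transform of $\cX$, and their parities differ at adjacent vertices. If $g=0$, one of these surfaces would be an odd Hirzebruch surface, which has a negative section. So $g\ge1$. Theorem~\ref{theo:exist} now applies to every K\"ahler class in the open cone $\{c_1(X)\cdot\Omega>0\}$, which contains $F$.
\end{proof}

\begin{example}\label{ex:counter}
Let $g\ge1$, and mark three points of $\Sigma\times\PP^1$ with distinct coordinates in both factors. Constant sections contain at most one of them, and other sections have $S^2\ge4$. The surface is therefore stable for the weights $(\frac12,\frac12,\frac12)$, and the corresponding iterated blowup has no holomorphic vector fields. It is unstable for the weights $(\frac9{10},\frac1{10},\frac1{10})$. By Corollary~\ref{cor:C}, the blowup is neither basically CSCK nor basically K-stable.
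\end{example}

\begin{rmk}\label{rmk:sharp}
The lower bound on $c_1(X)\cdot\Omega$ in (a) cannot be removed. For $g\ge2$, blow up $\Sigma\times\PP^1$ at $(y_1,0)$ and $(y_2,\infty)$. Give area $1/2$ to both exceptional curves, and a rational area $\delta>0$ to the proper transform $S$ of $\Sigma\times\{0\}$. Both weights are $1/2$, so $\cX$ is polystable. We have
\[
d(x)=\delta+\min(x,1-x),\qquad c_1(X)\cdot\Omega=2\delta+2-2g .
\]
As $\delta\to0$, $I(xS)$ tends to $(2g-2)x(2x-1)$ on $(0,\frac12]$, and the integral of this function is negative. For small $\delta$, the section $S$ therefore destabilizes $(X,\Omega)$ in the sense of \cite{RT}, and $\Omega$ contains no CSCK metric.
\end{rmk}

\begin{thebibliography}{99}
\bibitem{AZ} H. Abban, Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022).
\bibitem{AT} V. Apostolov, C. T{\o}nnesen-Friedman, \emph{A remark on K\"ahler metrics of constant scalar curvature on ruled complex surfaces}, Bull. London Math. Soc. 38 (2006).
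\bibitem{AP} C. Arezzo, F. Pacard, \emph{Blowing up and desingularizing constant scalar curvature K\"ahler manifolds}, Acta Math. 196 (2006).
\bibitem{BDL} R. Berman, T. Darvas, C. H. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{BJ1} S. Boucksom, M. Jonsson, \emph{A non-Archimedean approach to K-stability, I}, arXiv:2107.11221.
\bibitem{BJ2} S. Boucksom, M. Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}, J. Reine Angew. Math. 805 (2023).
\bibitem{BJ3} S. Boucksom, M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.
\bibitem{BJT} S. Boucksom, M. Jonsson, A. Trusiani, \emph{Weighted extremal K\"ahler metrics on resolutions of singularities}, 2024.
\bibitem{CC} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).
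\bibitem{DZ} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint, 2025.
\bibitem{DL} R. Dervan, E. Legendre, \emph{Valuative stability of polarised varieties}, Math. Ann. 385 (2023).
\bibitem{DR} R. Dervan, J. Ross, \emph{K-stability for K\"ahler manifolds}, Math. Res. Lett. 24 (2017).
\bibitem{Don} S. K. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002).
\bibitem{His} T. Hisamoto, \emph{Stability and coercivity for toric polarizations}, arXiv:1610.07998.
\bibitem{JY} S. Jubert, C. Yin, \emph{On the effective Yau--Tian--Donaldson conjecture for projective bundles}, arXiv:2602.13133.
\bibitem{Kol} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem{LS} C. LeBrun, M. Singer, \emph{Existence and deformation theory for scalar-flat K\"ahler metrics on compact complex surfaces}, Invent. Math. 112 (1993).
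\bibitem{Li} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{LL} Y. Li, Z. Li, \emph{Uniform K-stability of $G$-varieties of complexity 1}, arXiv:2407.14901.
\bibitem{Liu} J. Liu, \emph{Disproof of the Yau--Tian--Donaldson conjecture}, arXiv:2608.19301.
\bibitem{MW} P. Mesquita-Piccione, D. Witt Nystr\"om, \emph{A transcendental non-Archimedean Calabi--Yau theorem with applications to the cscK problem}, arXiv:2509.09442.
\bibitem{Rol} Y. Rollin, \emph{K-stability and parabolic stability}, arXiv:1303.2332.
\bibitem{RS1} Y. Rollin, M. Singer, \emph{Non-minimal scalar-flat K\"ahler surfaces and parabolic stability}, Invent. Math. 162 (2005).
\bibitem{RS2} Y. Rollin, M. Singer, \emph{Construction of K\"ahler surfaces with constant scalar curvature}, J. Eur. Math. Soc. 11 (2009).
\bibitem{RS3} Y. Rollin, M. Singer, \emph{Constant scalar curvature K\"ahler surfaces and parabolic polystability}, J. Geom. Anal. 19 (2009).
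\bibitem{RT} J. Ross, R. Thomas, \emph{An obstruction to the existence of constant scalar curvature K\"ahler metrics}, J. Differential Geom. 72 (2006).
\bibitem{SD} Z. Sj\"ostr\"om Dyrefelt, \emph{K-semistability of cscK manifolds with transcendental cohomology class}, J. Geom. Anal. 28 (2018).
\bibitem{Sze} G. Sz\'ekelyhidi, \emph{Extremal metrics and K-stability}, PhD thesis, arXiv:math/0611002.
\bibitem{Tip} C. Tipler, \emph{Extremal K\"ahler metrics on blow-ups of parabolic ruled surfaces}, arXiv:1104.4315.
\bibitem{Tro} M. Troyanov, \emph{Prescribing curvature on compact surfaces with conical singularities}, Trans. Amer. Math. Soc. 324 (1991).
\bibitem{Tru1} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.
\bibitem{Tru2} A. Trusiani, \emph{On the transcendental Yau--Tian--Donaldson conjecture}, arXiv:2609.31089.
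\end{thebibliography}

\end{document}
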